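# The band width threshold for optimal delocalization in dimensions $d\ge 3$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the Gaussian block random band matrix (the Wegner orbital model) with $N$ sites, band width $W$ and coupling $g$, on a torus of dimension $d\ge3$. For fixed $g$, we prove that the bulk eigenvectors satisfy the optimal bound $\|\psi\|_\infty^2=O(N^{-1}\log N)$ if and only if $W^d\gtrsim\log N$, and that they are equidistributed over all blocks if and only if $W^d\gg\log N$. The optimal bound also holds for small couplings, provided $g^2W^d\ge C\log N$. In that range each bulk eigenvector agrees entrywise with a uniformly distributed unit vector, up to a relative error of order $(\log N/(g^2W^d))^{1/2}$. For fixed $W$, we show that $\|\psi\|_\infty^2\ge N^{-1+c/W^d}$.

## 1. Introduction

Random band matrices are a standard testing ground for the metal–insulator transition predicted by Anderson [1]. They are indexed by the $N$ points of a $d$-dimensional torus, and their entries vanish beyond a distance $W$ from the diagonal. Their bulk eigenvectors are expected to be extended when $W\gg\sqrt N$ for $d=1$, when $W\gg\sqrt{\log N}$ for $d=2$, and for all large $W$ when $d\ge3$.

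For $d=1$, delocalization for $W\ge N^{1/2+\epsilon}$ is due to Yau and Yin [22], and was extended to general entries in [9]. See [5] for localization and [10] for the critical window. For $W\ge N^\epsilon$, a weak form of delocalization was obtained in high dimensions in [20], and the planar case was settled in [8]. Dubova, Yang, Yau and Yin [6] treated all $d\ge3$. For the block model with coupling $g$, they proved that with high probability all bulk eigenvectors satisfy
$$
\|\psi\|_\infty^2\le N^{-1+\tau}\qquad\text{if } W\ge N^{\epsilon}\text{ and } W^{-d/2+\epsilon}\le g\le\epsilon^{-1}, \tag{1.1}
$$
for any fixed $\epsilon,\tau>0$. Lai and Yang [12] have since reached $W\ge(\log N)^{1+\epsilon}$ for $d=2$, with the bound $(\log W)^{10}(\log N)^2/N$. They also show that the entrywise local law can fail at smaller widths, and they anticipate a polylogarithmic condition for $d\ge3$. For the Anderson model at weak disorder, the preprint [14] reports absolutely continuous spectrum, and Yang and Yin [21] prove delocalization in finite volume.

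For Wigner matrices, the true order of $\|\psi\|_\infty^2$ is $N^{-1}\log N$ [19, 2], and the fluctuations are Gumbel [3, 15]. In this paper we determine which band widths give this order when $d\ge3$.

* We replace $N^\tau$ in (1.1) by $C\log N$, and its lower bounds on $W$ and $g$ by $g^2W^d\ge C_0\log N$.
* For fixed $g$, we prove the same bound for $W^d\ge\epsilon\log N$ with any $\epsilon>0$, and we disprove it for $W^d=o(\log N)$.
* For fixed $g$, we show that quantum unique ergodicity (QUE) holds uniformly over blocks and bulk eigenvectors exactly when $W^d/\log N\to\infty$.

The threshold $W^d\asymp\log N$ is not the Anderson transition. Below it, eigenvectors acquire high local peaks, as predicted by the theory of anomalously localized states [13]. Two questions are left open here. We prove no upper bound for $W^d=o(\log N)$. We also do not show that the logarithm is necessary when $g\to0$, although localization is known for $g^2W^d\ll1$ [16].

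We now describe the proof. We replace part of the randomness on a bounded set $O$ of blocks by an absorbing potential, and estimate the resolvent at real energy. For this we use the Brownian flow of [18, 7, 22]. Two ideas are shared with [14], and with its Brownian version [21]: a self-consistent diagonal correction of the spectral parameter, and the use of the inverse of the Laplacian given by Ward's identity. Closing the flow with operator and Hilbert–Schmidt norms of resolvent blocks is an idea of [12].

Three further ingredients lead to the threshold.

1. At a fixed time, the Hilbert–Schmidt norms control the operator norms up to a constant. The flow therefore has to control only a family of effective resistances.
2. At leading order these resistances do not increase, and their relative error is $O(1/(g^2W^d))$ per unit of logarithmic time. If $W^d=\epsilon\log N$, they may grow by a large constant factor. We absorb this factor by spreading the sources over many blocks, which is possible by transience.
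3. A Kac–Rice formula on one block expresses an eigenvector as the resolvent applied to a nearly uniform random vector.

The lower bounds come from a change of variables that amplifies one entry of an eigenvector and fixes its eigenvalue. Rescaling matrix entries to create fluctuations goes back to Schenker [17].

**Notations.** Constants $c,C$ depend only on the parameters $d,\kappa,\mathfrak d,D$ fixed below. An event holds *with high probability* (w.h.p.) if it fails with probability at most $N^{-D'}$, where $D'$ can be made as large as needed by changing the constants. With $n=W^d$ and $P_a$ the projection onto block $a$, we write
$$
A_{ab}=P_aAP_b,\qquad \operatorname{tr}=n^{-1}\operatorname{Tr},\qquad\langle A\rangle_a=\operatorname{tr}P_aA,\qquad\|A\|_p^p=\operatorname{tr}|A|^p .
$$
The operator and Euclidean norms are denoted by $\|\cdot\|$. Vectors indexed by blocks have norms $|\cdot|_p$ and inner product $(\cdot,\cdot)$, and are also regarded as diagonal matrices. Inequalities between vectors or matrices indexed by blocks are entrywise.

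## 2. The model and main results

### 2.1. Main results

Let $\Lambda=\mathbb Z_L^d$ with $L\ge3$. Each $a\in\Lambda$ labels a block of $n=W^d$ sites, so $N=nL^d$. The Hermitian matrix $H$ has centered Gaussian entries, independent up to symmetry, real on the diagonal and circular complex elsewhere. It has *profile* $S$, meaning that for $x$ in block $a$ and $y$ in block $b$,
$$
\mathbb E|H_{xy}|^2=\frac{S_{ab}}n,\qquad S_{ab}=\frac{\mathbf 1_{a=b}+g^2\mathbf 1_{a\sim b}}{1+2dg^2}.
$$
This is the random band matrix model of [6]. Let $\lambda_1<\dots<\lambda_N$ be its eigenvalues and $\psi_k$ its unit eigenvectors, with independent uniform phases.

Fix $d\ge3$, $\kappa,\mathfrak d\in(0,1)$ and $D>0$. Throughout, $0<g\le\mathfrak d^{-1}$ and $N$ is large enough. Set
$$
\mathcal B=\{k:|\lambda_k|\le2-\kappa\},\qquad r_k(a)=L^d\|P_a\psi_k\|^2,\qquad\beta=g^2W^d .
$$

**Theorem 2.1 (Optimal delocalization).** *There are constants $C_0,C$ with the following property. Assume that either*

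(I) $g^2W^d\ge C_0\log N$, *or*

(II) $g\ge\mathfrak d$ *and* $W^d\ge\mathfrak d\log N$.

*Then*
$$
\mathbb P\Big(\max_{k\in\mathcal B}\|\psi_k\|_\infty^2\le\frac{C\log N}{N}\Big)\ge1-N^{-D}.
$$

**Theorem 2.2 (Uniform QUE).** *Assume* (I)*, and let $\Psi=(\log N/\beta)^{1/2}$. One can couple $H$ with vectors $u_1,\dots,u_N$, each uniformly distributed on the unit sphere of $\mathbb C^N$, so that with probability at least $1-N^{-D}$,*
$$
|r_k(a)-1|\le C\Psi,\qquad|\psi_k(x)-u_k(x)|\le C\Psi\,|u_k(x)|\qquad\text{for all }k\in\mathcal B\text{ and all }a,x.
$$

The classical facts about uniform vectors now carry over. Let $k=k(N)$ satisfy $\mathbb P(k\in\mathcal B)\to1$. If $\beta\gg\log N$, then $N\|\psi_k\|_\infty^2/\log N\to1$ in probability. If $\beta\gg(\log N)^3$, then $N\|\psi_k\|_\infty^2-\log N$ converges to the standard Gumbel law.

**Theorem 2.3 (Lower bounds).** *There is $c>0$ such that the following holds for every index $k$.*

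(i) *If $W^d\le c\log N$, then*
$$\mathbb P\big(|\lambda_k|\le2,\ N\|\psi_k\|_\infty^2\le W^dN^{c/W^d}\big)\le N^{-1/2}.$$

(ii) *If $W^d\le N^{1/4}$, then*
$$\mathbb P\big(|\lambda_k|\le2,\ \max_ar_k(a)\le1+c\min(1,W^{-d}\log N)^2\big)\le N^{-1/2}.$$

In particular, for fixed $W$ the bound in (1.1) is false when $\tau<c/W^d$.

**Corollary 2.4 (The thresholds).** *Fix $g>0$, and take any sequence of pairs $(W,L)$ with $N\to\infty$.*

(a) *$\max_{k\in\mathcal B}N\|\psi_k\|_\infty^2/\log N$ is bounded in probability if and only if $\liminf W^d/\log N>0$.*

(b) *$\max_{k\in\mathcal B}\max_a|r_k(a)-1|\to0$ in probability if and only if $W^d/\log N\to\infty$.*

*Proof.* Sufficiency follows from Theorems 2.1 and 2.2. For necessity, note that $N^{-1}\operatorname{Tr}H^2\to1$ in probability. Since $2-\kappa>1$, we have $|\mathcal B|\ge cN$ with probability tending to one. The expected number of exceptional indices in Theorem 2.3 is at most $N^{1/2}$. Apply (i) along a subsequence with $\alpha=W^d/\log N\to0$, noting that $\alpha e^{c/\alpha}\to\infty$. Apply (ii) along a subsequence with $\alpha$ bounded. ∎

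### 2.2. The absorbing set and the stochastic flow

We call *regime I* the case where (I) holds. We call *regime II* the case where (II) holds and (I) fails; there $g\asymp1$, $n\asymp\log N$ and $L\to\infty$. Taking $C_0\ge1$, we have $\beta\ge\mathfrak d^3\log N$ and $n\ge c\log N$ in both regimes.

Let $O\subset\Lambda$ be a single block in regime I, and a set of $J$ blocks in regime II, where $J$ is a large constant. In Sections 3–5, constants do not depend on $C_0$ or $J$ unless written $C_J$. The $o(1)$ terms may depend on them.

Let $\sigma\le S_{aa}/2$ be a small constant, fixed in Section 3. Write $H=H_\infty+V$, where the summands are independent and have profiles $S-\sigma\mathbf 1_O$ and $\sigma\mathbf 1_O$. For $|E|\le2-\kappa$, let $m=(-E+\mathrm i\sqrt{4-E^2})/2$. Then $|m|=1$, $E+m=-1/m$ and $\operatorname{Im}m\ge c$.

**Theorem 2.5 (Local law).** *In either regime, w.h.p. the following holds for all $|E|\le2-\kappa$. The resolvent $G=(H_\infty-E-\sigma mP_O)^{-1}$ exists, and*
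$$
\max_{a,b}\|G_{ab}\|\le Cg^{-2},\qquad\max_a|\langle G\rangle_a-m|\le\frac{C\sqrt{\log N}}\beta,\qquad\max_{o\in O}\sigma|\operatorname{tr}G_{oo}^2|\le\frac13 .
$$

We define the flow in a logarithmic time $s\ge0$. Let $\tau_a=\sigma$ for $a\in O$ and $\tau_a=\sigma e^{-s}$ otherwise, and put $\mathsf t=\tau\mathbf 1_{O^c}$. Let $H_0$ have profile $S-\sigma I$. We obtain $H_s$ by adding independent Hermitian Brownian motions to the diagonal blocks outside $O$, timed so that $H_s$ has profile $S-\tau$. For $\omega\in\mathbb C_+^\Lambda$, set
$$
z=E+\tau\omega,\qquad\eta=\operatorname{Im}z,\qquad G=G_s(\omega)=(H_s-z)^{-1}.
$$
For any such resolvent we write
$$
\gamma_a=\langle G\rangle_a,\quad v=\operatorname{Im}\gamma,\quad T_{ab}=\|G_{ab}\|_2^2,\quad T^{\rm s}=\tfrac12(T+T^\top),\quad\widetilde T_{ab}=\operatorname{tr}G_{ab}G_{ba},
$$
$$
\mathsf L=\eta^{1/2}G,\qquad\mathsf R=G\eta^{1/2},\qquad\widehat G=\eta^{1/2}G\eta^{1/2}.
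$$
Ward's identity gives
$$
\mathsf R\mathsf R^*=\mathsf L^*\mathsf L=\operatorname{Im}G,\qquad\|\widehat G\|\le1,\qquad T\eta=T^\top\eta=v. \tag{2.1}
$$
These relations and the next lemma only require that $\eta\ge0$ and that $G$ exists.

**Lemma 2.6.** *Suppose $v\le C$. Let $G'$ correspond to $z'=z+\eta\vartheta$, where $|\vartheta|_\infty=t\le1/2$. Then*
$$
|\gamma'-\gamma|_\infty\le Ct,\qquad\|G'_{ab}-G_{ab}\|\le2t\max_c\|G_{cc}\|,\qquad\|G'_{ab}-G_{ab}\|_2\le2t\max_cT_{cc}^{1/2},
$$
$$
\sum_b\eta_b\big(|T'^{\,\rm s}_{ab}-T^{\rm s}_{ab}|+|\widetilde T'_{ab}-\widetilde T_{ab}|\big)\le Ct .
$$

*Proof.* We have $G'-G=\mathsf R\vartheta(1-\widehat G\vartheta)^{-1}\mathsf L$. The first three bounds follow from (2.1) and Hölder's inequality; for the third, use $\|P_a\mathsf R\|_4^2=\|\operatorname{Im}G_{aa}\|_2$. The norms $\|P_a(G'-G)\eta^{1/2}\|_2$ and $\|\eta^{1/2}(G'-G)P_a\|_2$ are at most $Ct$, so Cauchy–Schwarz gives the last bound. ∎

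### 2.3. Proof of the main results

Let $O=\{o\}$, and regard $V$ as an $n\times n$ GUE matrix. For Hermitian $A$, consider the expected counting measure of the eigenpairs $(\mu,w)$ of $A+V$, where $w$ is a unit vector modulo phase. Let $\nu_A(\mathrm dw)$ be its density in $\mu$ at $\mu=0$. Let $A(E)$ be the Schur complement of $H_\infty-E$ onto block $o$, and put $w_k=P_o\psi_k/\|P_o\psi_k\|$. The next lemma is proved in Section 6.

**Lemma 2.7.** (i) *For almost every $H_\infty$ and all Borel $F\ge0$,*
$$
\mathbb E_V\sum_k\|P_o\psi_k\|^2F(\lambda_k,w_k)=\int\mathrm dE\int F(E,w)\,\nu_{A(E)}(\mathrm dw).
$$

(ii) *Suppose that $M=(A-\zeta)^{-1}$ satisfies $\zeta=\sigma\operatorname{tr}M$, $\operatorname{Im}\zeta\ge c$ and $\sigma|\operatorname{tr}M^2|\le1/2$. Put $\xi=(A-\zeta)w/\|(A-\zeta)w\|$. If a Borel set $\mathcal X$ of unit vectors modulo phase has uniform probability $p$, then*
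$$
\nu_A(\xi\in\mathcal X)\le n^C(p^c+e^{-cn})\int\mathrm d\nu_A .
$$

*Proof of Theorem 2.2.* Fix $o$, and condition on $H_\infty$ in the event of Theorem 2.5. Let $G(\zeta)=(H_\infty-E-\zeta P_o)^{-1}$, so that $G(\zeta)_{oo}=(A(E)-\zeta)^{-1}$.

By Lemma 2.6, the map $\zeta\mapsto\sigma\langle G(\zeta)\rangle_o$ has derivative of modulus at most $1/2$ on a disc of constant radius about $\sigma m$. It therefore has a fixed point $\zeta=\sigma m+O(\sqrt{\log N}/\beta)$, to which Lemma 2.7(ii) applies. The first two bounds of Theorem 2.5 remain valid for $G=G(\zeta)$.

If $H\psi=E\psi$, then $(H_\infty-E-\zeta P_o)\psi=(A(E)-\zeta)P_o\psi$. So $\psi$ is a multiple of $GP_o\xi$, and its block masses are proportional to
$$
\xi^*Q_a\xi,\qquad Q_a=(\operatorname{Im}\zeta)\,G_{ao}^*G_{ao}.
$$
By (2.1), $\operatorname{tr}Q_a=v_a=\operatorname{Im}m+O(\Psi)$ and $\|Q_a\|=\|\operatorname{Im}G_{aa}\|\le Cg^{-2}$. For uniform $\xi$ and $t\le1$, Bernstein's inequality gives
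$$
\mathbb P(|\xi^*Q_a\xi-\operatorname{tr}Q_a|>t)\le Ce^{-c\beta t^2}.
$$
Take $t$ to be a large multiple of $\Psi$, and then take $C_0$ large. The measure in Lemma 2.7(i) has total mass $n$, so Lemma 2.7 yields
$$
\mathbb E\sum_{k\in\mathcal B}\|P_o\psi_k\|^2\,\mathbf 1\big(\max_a|r_k(a)-1|>C\Psi\big)\le N^{-D-2}.
$$
Summing over $o$ proves the first assertion.

The law of $H$ is invariant under conjugation by block diagonal unitaries. Given $\lambda_k$ and $r_k$, the directions of the vectors $P_a\psi_k$ are therefore independent and uniform. Let $u_k$ have these directions, and block norms taken from an independent uniform unit vector. Then $u_k$ is uniform, and w.h.p. $L^d\|P_au_k\|^2=1+O(\sqrt{\log N/n})$ for all $a,k$. This gives the second assertion. ∎

*Proof of Theorem 2.1.* In regime I, combine Theorem 2.2 with $\mathbb P(N|u_k(x)|^2>t)=(1-t/N)^{N-1}$ and a union bound.

In regime II, if $H\psi=E\psi$, then $\psi=-G(V+\sigma m)P_O\psi$ with $G$ as in Theorem 2.5. Since $\|V\|\le C$ w.h.p., every bulk eigenvector satisfies $\|P_a\psi\|^2\le C_J\|P_O\psi\|^2$ for all $a$. By a union bound, this holds for all translates of $O$. Averaging over them gives
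$$
\|\psi\|_\infty^2\le\max_a\|P_a\psi\|^2\le C_JL^{-d}=C_J\,n/N .
$$
Finally, $n\le C_0\mathfrak d^{-2}\log N$ in this regime. ∎

The proof of Theorem 2.5 has three steps. **Step 1** derives local estimates at a fixed time from a bound on $T$. **Step 2** uses them to control the growth of a propagator that dominates $T$. **Step 3** closes the bootstrap. We run the flow until the time $s_*\le C\log N$ given by $\sigma e^{-s_*}=N^{-10}$.

## 3. Step 1: Estimates at a fixed time

In this section $G=G_s(m)$, with $E$ and $s\le s_*$ fixed. Put $S'=S-\tau$. Since $S'_{aa}\ge c$ and
$$
|1-m^2S'_{aa}|-\sum_{b\ne a}S'_{ab}\ge S'_{aa}(1-\operatorname{Re}m^2)\ge c,
$$
diagonal dominance gives, uniformly in $\sigma$,
$$
\|(I-m^2S')^{-1}\|_{\infty\to\infty}\le C. \tag{3.1}
$$
Let $c_0\le\operatorname{Im}m/4$ be small in terms of this constant. Let $R=C_1g^{-2}\ge1$, where $C_1$ is fixed in Section 5, and define
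$$
\Omega=\{T\le5R,\ |\gamma-m|_\infty\le c_0\}.
$$
A *probe* is a vector $f=\mathbf e_a+\mathbf e_b$ in regime I, or $f=S^J(\mathbf e_a+\mathbf e_b)$ in regime II, where $a,b\in\Lambda$.

**Proposition 3.1.** *For small enough $\sigma$, there is $K=C_2R$ with $C_2\ge1$ such that w.h.p. the event $\Omega$ implies*

(a) $\|G_{ab}\|\le K$ *for all* $a,b$;

(b) $|\gamma-m|_\infty\le C\sqrt{\log N}/\beta$;

(c) $\sum_b|\widetilde T_{ab}|\tau_b\le1/4$ *for all* $a$.

*In regime II it also implies*

(d) $\mathsf E=(I-S+\tau)T^{\rm s}-I$ *satisfies* $|\mathsf E_{ab}|+\sum_c|\mathsf E_{ac}|\tau_c=o(1)$, *uniformly in* $a,b$;

(e) $\|f^{1/2}Gf^{1/2}\|_3^3\le C|T^{\rm s}f|_\infty^2$ *for every probe* $f$.

### 3.1. Proof of (a)

Fix $a,b$ and a unit vector $e\in\mathbb C^n$. We first show that
$$
\mathbb P(\Omega,\ |e^*G_{ab}e|\ge t)\le2(C/t)^{c\beta}. \tag{3.2}
$$
By unitary invariance we may take $e$ to be a coordinate vector. Let $x,y$ be the corresponding sites in blocks $a,b$. We treat $a\ne b$; if $a=b$, the same argument applies with one site.

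Let $G^\circ$ be the resolvent with $x,y$ removed, and let $h_x,h_y$ be the two removed columns. By Schur's formula, the norm of $G$ restricted to $\{x,y\}$ is at most the inverse of the least eigenvalue of the Gram matrix of $(\operatorname{Im}G^\circ)^{1/2}h_x$ and $(\operatorname{Im}G^\circ)^{1/2}h_y$. Thus $|G_{xy}|\ge t$ forces one of these vectors, say the first, to be within squared distance $2/t$ of the line through the other.

This squared distance equals $h_x^*\Gamma h_x$, where $\Gamma$ is positive semidefinite, independent of $h_x$, and differs from $\operatorname{Im}G$ by rank at most $5$. On $\Omega$ we have $\operatorname{tr}\operatorname{Im}G_{aa}\ge c$ and $\operatorname{tr}(\operatorname{Im}G_{aa})^2\le5R$. The inequality $\min(u,1)\ge u-u^2$ and interlacing then give
$$
\operatorname{Tr}\min\big(\Gamma_{aa}/(CR),1\big)\ge c\beta .
$$
Condition on any $\Gamma$ with this property. The entries of $h_x$ in block $a$ have variance at least $c/n$. By concavity of the logarithm,
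$$
\mathbb P(h_x^*\Gamma h_x\le2/t)\le e^{2\lambda/t}\det(1+c\lambda\Gamma_{aa}/n)^{-1}\le e^{2\lambda/t}(1+c\lambda/\beta)^{-c\beta}.
$$
Taking $\lambda=\beta t$ proves (3.2).

Now let $e$ be uniform and independent of $H_s$, and suppose $\|G_{ab}\|\ge K=16tR$. One of the matrices $\pm\operatorname{Re}G_{ab}$, $\pm\operatorname{Im}G_{ab}$, call it $A$, has an eigenvalue $\mu\ge K/2$. Write $e^*Ae=u\mu+(1-u)q$, where $u$ has the decreasing density $(n-1)(1-u)^{n-2}$ and is independent of $q$.

For each $q$, the values of $u$ with $|e^*Ae|<t$ form an interval of length at most $2t/(\mu-t)\le1/(2R)$. Its complement has probability at least $(1-1/(2R))^{n-1}\ge e^{-n/R}$. By (3.2),
$$
\mathbb P(\Omega,\ \|G_{ab}\|\ge K)\le2e^{n/R}(C/t)^{c\beta}.
$$
Since $n/R\asymp\beta\ge\mathfrak d^3\log N$, a large constant $t$ gives (a). ∎

### 3.2. Proof of (b)–(d)

We use a change of variables in the manner of [11]. Write $H_s=H'+X$ with independent summands, where $X$ is Gaussian with some profile $\Sigma$. For a smooth matrix-valued function $F$, define
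$$
\mathcal D(F)=\operatorname{tr}XF-\widetilde{\mathbb E}\operatorname{tr}(\widetilde X\,\partial_{\widetilde X}F),
$$
where $\widetilde X$ is an independent copy of $X$ and $\widetilde{\mathbb E}$ averages over it.

**Lemma 3.2.** *Let $\mathcal N\subset\Lambda$ have bounded size, let $F=P_{\mathcal N}FP_{\mathcal N}$, and let $Y$ be a smooth real function. Suppose that on the set where $\max\|G_{ab}\|\le2K$, $T\le10R$ and $|\gamma-m|_\infty\le2c_0$,*
$$
\|F\|\le CK,\qquad\operatorname{Re}\mathcal D(F)\ge Y-CK/n,\qquad|\partial_uY|\le CK\|u\|
$$
*for all variations $u=P_{\mathcal N}uP_{\mathcal N}$ of $X$. Then w.h.p. $\Omega$ implies $Y\le C\sqrt{\log N}/\beta$.*

*Proof.* Condition on $H'$, and consider the flow $\dot X_{ab}=-\Sigma_{ab}(F+F^*)_{ab}$. By Liouville's formula, it expands the Gaussian measure at the logarithmic rate $2n^2\operatorname{Re}\mathcal D(F)$.

Start at a point where $\Omega$ and (a) hold and $Y\ge y$, with $CK/n\le y\le1$. Run the flow for time $cy/K^2$. Then $X$ moves by at most $Ccy/K$ in norm, inside $\mathcal N$. For small $c$, the resolvent expansion keeps the trajectory in the stated set, and $\operatorname{Re}\mathcal D(F)\ge y/2$ along it.

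The image of the set of starting points has probability at most one. So that set has probability at most $\exp(-cy^2n^2/K^2)$. Take $y=C\sqrt{\log N}/\beta$. ∎

Let $X=H_s$, and let $\mathcal N$ consist of $a$ and its neighbours. For $F=P_{\mathcal N}GP_a$, the identity $H_sG=1+zG$ gives
$$
\mathcal D(F)=1+(z_a+(S'\gamma)_a)\gamma_a .
$$
We have $|\partial_u\gamma_c|\le CR\|u\|$. Lemma 3.2, applied to $\pm F$ and $\pm\mathrm iF$, bounds $|\mathcal D(F)|$ by $C\sqrt{\log N}/\beta$. In terms of $\delta=\gamma-m$, this reads
$$
((I-m^2S')\delta)_a=m\delta_a(S'\delta)_a+O(\sqrt{\log N}/\beta).
$$
Now (3.1) and the choice of $c_0$ give (b).

Next, let $(G^\#,T^\#,\gamma^\#,m^\#)$ be either $(G,\widetilde T,\gamma,m)$ or $(G^*,T,\bar\gamma,\bar m)$. For $F_b=P_{\mathcal N}GP_bG^\#P_a$,
$$
D_b:=\mathcal D(F_b)=(z_a+(S'\gamma)_a)T^\#_{ab}+\gamma^\#_a(I+S'T^\#)_{ab}.
$$
Put $w_b=N^{-1}+\mathbf 1_{a=b}+\sum_{c\in\mathcal N}(T_{cb}+T_{bc})$. On the set in Lemma 3.2,
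$$
|D_b|\le Cw_b,\qquad|\partial_uD_b|+|\partial_uw_b|\le CK\|u\|w_b,\qquad\|F_b\|\le Cnw_b .
$$
Fix $b_0\in\Lambda$, and set
$$
\pi_b=\tau_b+K^{-1}\mathbf 1_{b=b_0},\qquad F=\sum_b\pi_b\frac{\overline{D_b}}{w_b}F_b,\qquad Y=\sum_b\pi_b\frac{|D_b|^2}{w_b}.
$$
By (2.1), $\sum_b\pi_bw_b\le C$ and $\|F\|\le C\|P_{\mathcal N}G\pi^{1/2}\|\,\|\pi^{1/2}G^\#P_a\|\le CK$. Also $|\partial_uY|\le CK\|u\|$.

The difference $Y-\mathcal D(F)$ is the sum over $b$ of $\pi_b$ times the derivative of $\overline{D_b}/w_b$ in the complex direction $\widetilde{\mathbb E}[\operatorname{tr}(\widetilde XF_b)\widetilde X]$. This direction has norm at most $Cn^{-2}\|F_b\|\le Cw_b/n$, so the difference is $O(K/n)$.

Lemma 3.2 gives $Y=o(1)$, and Cauchy–Schwarz gives $\sum_b\pi_b|D_b|=o(1)$. Together with (b),
$$
\sum_b\pi_b\big|\big((I-mm^\#S')T^\#-mm^\#I\big)_{ab}\big|=o(1). \tag{3.3}
$$
For $T^\#=\widetilde T$, (3.1) yields $\sum_b|\widetilde T_{ab}|\tau_b\le C\sigma+o(1)$, with the constant of (3.1). We fix $\sigma$ so that $C\sigma\le1/8$, which proves (c). For $T^\#=T$, (3.3) also holds for $T^\top$, because $H_s^\top$ has the same law as $H_s$. Since $K\le C$ in regime II, this proves (d). ∎

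### 3.3. Proof of (e)

We work on the blocks in the support of $f$, where $f\ge1/C_J$. Put $\Phi=f^{1/2}Gf^{1/2}$. On $\Omega$ we have $T_{cc}\ge|\gamma_c|^2\ge c$, so $c|f|_\infty\le|T^{\rm s}f|_\infty\le C$. By a dyadic decomposition, we may fix $\varrho\ge|f|_\infty$ and assume $Tf\le\varrho$ and $T^\top f\le\varrho$. Equivalently,
$$
\langle\Phi\Phi^*\rangle_c\le f_c\varrho,\qquad\langle\Phi^*\Phi\rangle_c\le f_c\varrho . \tag{3.4}
$$
Since $\|\Phi\|_3^3\le\|\Phi\|_2\|\Phi\|_4^2$, it suffices to show $\|\Phi\|_4^4\le C\varrho^3$.

Let $\alpha=c/\varrho$ with $c$ small. Write $H_s=H'+X$, where $X$ has the diagonal profile $\alpha f$, and put $\widehat X=f^{-1/2}Xf^{-1/2}$. By Schur's formula, $\Phi^{-1}-\widehat X$ does not depend on $X$ and has nonpositive imaginary part. Hence $M=(\Phi^{-1}-\widehat X-\alpha m)^{-1}$ does not depend on $X$, and
$$
\|M\|\le C\varrho,\qquad\Phi=M-M(\widehat X+\alpha m)\Phi .
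$$
Let $\mathsf F$ be a fixed word in $\Phi,\Phi^*,M^*$ and the projections. Apply Lemma 3.2, with constants depending on $J$, to $\pm F$ and $\pm\mathrm iF$, where $F=f^{-1/2}\Phi\mathsf FMf^{-1/2}$. Its hypotheses hold because the last identity expresses $\mathcal D(F)$ through traces of bounded matrices. By (b), the derivative of the first factor $\Phi$ cancels the term $\alpha m$ up to $o(1)$. With $\widetilde X$ now a copy of $\widehat X$, we get
$$
\operatorname{tr}\Phi\mathsf F=\operatorname{tr}M\mathsf F-\widetilde{\mathbb E}\operatorname{tr}\big(\widetilde X\Phi(\partial_{\widetilde X}\mathsf F)M\big)+o(1).
$$

The choice $\mathsf F=P_cM^*$ gives $\langle M^*M\rangle_c=\langle M^*\Phi\rangle_c+o(1)$. By (3.4), $\langle M^*M\rangle_c\le2f_c\varrho$. The choice $\mathsf F=\Phi^*\Phi\Phi^*$ gives
$$
\|\Phi\|_4^4=\operatorname{tr}M\mathsf F+\sum_c\frac\alpha{f_c}\Big[\langle\Phi\Phi^*\rangle_c\langle\mathsf FM\rangle_c+\langle\Phi\Phi^*\Phi\rangle_c\langle\Phi\Phi^*M\rangle_c+\langle(\Phi\Phi^*)^2\rangle_c\langle\Phi^*M\rangle_c\Big]+o(1).
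$$
By Cauchy–Schwarz, each of the last two products is at most $2f_c\varrho\langle(\Phi\Phi^*)^2\rangle_c$ in modulus. They are absorbed into the left side, since $\alpha\varrho$ is small. The remaining terms are at most $C\|M\|\|\Phi\|_3^3\le C\varrho^{3/2}\|\Phi\|_4^2$. Hence $\|\Phi\|_4^4\le C\varrho^3$. ∎

## 4. Step 2: Dynamics of the propagator

### 4.1. The electrical network

For $h\in\mathbb R^\Lambda$ vanishing on $O$, define
$$
\mathcal E(h)=\frac12\sum_{a,b}\eta_aT_{ab}\eta_b(h_a-h_b)^2=\frac12\|[h,\widehat G]\|_2^2,\qquad[h,\widehat G]=\mathsf L[H_s,h]\mathsf R. \tag{4.1}
$$
The second identity shows that $\mathcal E$ is almost surely positive definite. By (2.1), its matrix on $O^c$ is $\mathcal L=\eta v-\eta T^{\rm s}\eta$.

We call $\omega$ *self-consistent* if $\gamma=\omega$, so that $\eta=\tau v$. In that case we define the *propagator*
$$
\Theta=\sum_{j\ge0}T^{\rm s}(\mathsf tT^{\rm s})^j\ \ge\ T^{\rm s}.
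$$
The series converges by positivity of $\mathcal L$ and the Perron–Frobenius theorem. Using $T^{\rm s}\eta=v$, we find
$$
\mathcal L^{-1}=v^{-1}(\mathsf t^{-1}+\Theta)v^{-1}\ \text{ on }O^c,\qquad\Theta(\eta\mathbf 1_O)=v. \tag{4.2}
$$

**Proposition 4.1.** *Let $f\ge0$ with $|f|_1=2$. Put $\varepsilon=K/n$, and let $\varepsilon K\le\varrho\le CK$. Suppose that, up to a stopping time, $\omega$ is a self-consistent smooth function of $(s,H_s)$, and that $G=G_s(\omega)$ satisfies*
$$
|\omega-m|_\infty\le c_0,\qquad\|G_{ab}\|\le2K,\qquad\sum_b|\widetilde T_{ab}|\tau_b\le\tfrac12,
$$
$$
\Theta\le R,\qquad\Theta f\le\varrho,\qquad\|f^{1/2}Gf^{1/2}\|_3^3\le\varrho^2 .
$$
*Then, up to that time, $(f,\Theta f)$ has drift at most $C\varepsilon\varrho$, and its quadratic variation grows at rate at most $C\varepsilon^2\varrho^2$.*

We use a variational formula. For general $(H_s,z)$, put $\chi=f+\eta h$ and
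$$
\mathcal A(h)=(\chi,T\chi)-\sum_c\eta_cv_ch_c^2=\|\Phi\|_2^2+\operatorname{tr}UhU^*+\operatorname{tr}U'^*hU'-\tfrac12\|\mathsf C\|_2^2, \tag{4.3}
$$
where
$$
\Phi=f^{1/2}Gf^{1/2},\qquad U=f^{1/2}\mathsf R,\qquad U'=\mathsf Lf^{1/2},\qquad\mathsf C=[h,\widehat G].
$$
The Hessian of $\mathcal A$ in $h$ is $-2\mathcal L$, and the maximizer solves $T^{\rm s}\chi=vh$ on $O^c$. At a self-consistent point this gives $T^{\rm s}\chi=\Theta f$ and
$$
\max_h\mathcal A=(f,\Theta f)=\|\Phi\|_2^2+\mathcal E(h).
$$
From now on $h$ is the maximizer. Since $UU^*=U'^*U'=\operatorname{Im}\Phi$, the hypotheses give
$$
|h|_\infty+|T^{\rm s}f|_\infty+\|\Phi\|_2^2+\|\mathsf C\|_2^2\le C\varrho,\quad\|U\|_2\le C,\quad\|U\|^2\le CK,\quad\|\Phi^*U\|_2+\|U'\Phi^*\|_2\le C\varrho . \tag{4.4}
$$
Exchanging $G$ and $G^*$ exchanges the two middle terms of (4.3), so we estimate only one of them.

### 4.2. The self-consistent parameter

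Let $X$ be Gaussian with the diagonal profile $\mathsf t$. It has the covariance of $\mathrm dH_s$ per unit time. In the rest of Section 4, $\mathbb E$ averages over $X$ only. For fixed matrices $A,A'$,
$$
\mathbb E\|AXA'\|_2^2=\sum_c\mathsf t_c\|AP_c\|_2^2\|P_cA'\|_2^2,\qquad\mathbb E|\operatorname{tr}XA|^2=n^{-2}\sum_c\mathsf t_c\|A_{cc}\|_2^2 . \tag{4.5}
$$
In particular,
$$
\mathbb E\|AX\mathsf R\|_2^2\le\|A\eta^{1/2}\|_2^2,\qquad\mathbb E|\operatorname{tr}XAA'|^2\le Cn^{-2}\|\eta^{1/2}A\|_2^2\max_c\|A'P_c\|^2 . \tag{4.6}
$$
The first bound also holds with $\mathsf L^*$ in place of $\mathsf R$.

We have $\mathrm dz=-\mathsf t\gamma\,\mathrm ds+\tau\,\mathrm d\omega$. The martingale part of $\mathrm d\omega$ is linear in $\mathrm dH_s$; denote its value at $X$ by $v\theta$. Denote the drift of $\omega$ by $v\theta^0$. Write $\partial_X$ for the derivative in $H_s$ along $X$, and $\partial_\vartheta$ for the derivative in $z$ along $\eta\vartheta$. Directions are held fixed in second derivatives.

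By Itô's formula, a smooth function $F(H_s,z)$ has quadratic variation rate $\mathbb E|\partial_XF+\partial_\theta F|^2$ and drift
$$
\mathscr GF+\partial_{\theta^0}F+\mathbb E\big(\partial_X\partial_\theta F+\tfrac12\partial_\theta^2F\big). \tag{4.7}
$$
Here $\mathscr G$ is $\frac12\mathbb E\partial_X^2$ minus the derivative in $z$ along $\mathsf t\gamma$. Since $\mathbb EXGX=\mathsf t\gamma$,
$$
\mathscr GG=0,\qquad\mathscr GT=T\mathsf tT,\qquad\mathscr G\eta=-\mathsf tv. \tag{4.8}
$$
With $\vartheta'=\frac12\operatorname{Im}\vartheta$, we also have
$$
\partial_\vartheta G=\mathsf R\vartheta\mathsf L,\qquad\partial_\vartheta\mathsf L=(\vartheta'+\widehat G\vartheta)\mathsf L,\qquad\partial_\vartheta\mathsf R=\mathsf R(\vartheta'+\vartheta\widehat G). \tag{4.9}
$$

The equation $\omega=\gamma$ gives $(I-\widetilde T\tau)(v\theta)=\partial_X\gamma$. By (4.6), $\mathbb E|\partial_X\gamma_a|^2\le C\varepsilon^2$. Summing the Neumann series, we obtain
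$$
\max_a\mathbb E|\theta_a|^2\le C\varepsilon^2. \tag{4.10}
$$

We record two consequences. For a matrix-valued function $A$, put $[A]^2=\|A\|_2^2+\mathbb E\|\partial_XA\|_2^2$.

**(R1)** Suppose that $\partial_\vartheta F$ is a bounded linear combination of terms $\operatorname{tr}\vartheta AA'$ and their conjugates, where $A,A'$ do not depend on $\vartheta$ and $[A][A']\le Ck$. Then
$$
|\partial_\vartheta F|\le Ck|\vartheta|_\infty,\qquad\mathbb E|\partial_\theta F|^2\le C\varepsilon^2k^2,\qquad\mathbb E|\partial_X\partial_\theta F|\le C\varepsilon k .
$$
The first two bounds use $\sum_c|\langle AA'\rangle_c|\le\|A\|_2\|A'\|_2$. The third uses Cauchy–Schwarz with $\mathbb E\|\theta A\|_2^2\le C\varepsilon^2\|A\|_2^2$ and $\mathbb E\|A'\theta\|_2^2\le C\varepsilon^2\|A'\|_2^2$.

**(R2)** If a quadratic form in $(\operatorname{Re}\vartheta,\operatorname{Im}\vartheta)$ is bounded by $k|\vartheta|_\infty^2$, then its expectation at $\vartheta=\theta$ is $O(\varepsilon^2k)$. This follows from (4.10) and Grothendieck's inequality, which says that $|\sum q_{ij}\langle x_i,y_j\rangle|\le C\|q\|_{\infty\to1}$ for vectors of norm at most one in a Hilbert space.

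Now $\partial_\vartheta\gamma_a=\operatorname{tr}(\vartheta\,\mathsf LP_a\cdot P_a\mathsf R)$, and $[\mathsf LP_a]+[P_a\mathsf R]\le C$ by (4.6). Also $|\partial_\vartheta^2\gamma_a|\le C|\vartheta|_\infty^2$. Applying (4.7) to $\omega=\gamma$ gives $(I-\widetilde T\tau)(v\theta^0)=O(\varepsilon)$. Therefore
$$
|\theta^0|_\infty\le C\varepsilon. \tag{4.11}
$$

### 4.3. Proof of Proposition 4.1

We apply (4.7) to $F=\max_h\mathcal A$. Its first derivatives are those of $\mathcal A$ at fixed $h$. Its second derivative in a given direction has the extra term $2(\mathsf q,\mathcal L^{-1}\mathsf q)$, where $\mathsf q$ is the derivative of $\frac12\nabla_h\mathcal A$ in that direction. We first treat $\mathcal A$ at fixed $h$, and then the extra term.

*The leading drift.* By (4.8),
$$
\mathscr G\mathcal A=\sum_c\mathsf t_c\,(T\chi-vh)_c\,(T^\top\chi-vh)_c\le0,
$$
because the two factors sum to zero at the maximizer.

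*Terms containing $\theta$ or $\theta^0$.* We have $\partial_X\widehat G=-\mathsf LX\mathsf R$. By (4.6), multiplication by $\widehat G$ or $\widehat G^*$ on either side increases $[\,\cdot\,]$ by at most a constant factor. From
$$
\partial_XU=-f^{1/2}GX\mathsf R,\qquad\partial_X\mathsf C=-[h,\mathsf L]X\mathsf R-\mathsf LX[h,\mathsf R],
$$
we get $[U]+[U']\le C$ and $[\mathsf C]\le C\varrho^{1/2}$. Moreover, (4.5) gives
$$
\mathbb E\|(\partial_X\Phi^*)U\|_2^2\le C|Tf|_\infty\|U^*U\|_2^2\le C\varrho^2,
$$
and (4.6) gives $\mathbb E\|\Phi^*\partial_XU\|_2^2\le\|\Phi^*U\|_2^2$. So $[\Phi^*U]\le C\varrho$.

By (4.1) and (4.9), $\partial_\vartheta\mathcal A$ is made of the real parts of
$$
\operatorname{tr}(\Phi^*U\vartheta U'),\qquad\operatorname{tr}\big(U(\vartheta'+\vartheta\widehat G)hU^*\big),\qquad\operatorname{tr}\big(\mathsf C^*(\vartheta'+\widehat G\vartheta)\mathsf C\big),
$$
and of their mirror images. Hence (R1) applies with $k=\varrho$. Differentiating once more and using (4.4) gives $|\partial_\vartheta^2\mathcal A|\le CK|\vartheta|_\infty^2$, so (R2) applies with $k=CK$. By (4.11) and $\varepsilon K\le\varrho$, these terms contribute $O(\varepsilon\varrho)$ to the drift and $O(\varepsilon^2\varrho^2)$ to the quadratic variation rate.

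*The noise $\partial_X\mathcal A$.* It is made of terms $\operatorname{tr}XAA'$, their conjugates and their mirror images, where $(A,A')$ is one of
$$
(Gf^{1/2}\Phi^*,\ f^{1/2}G),\qquad(\mathsf RhU^*,\ f^{1/2}G),\qquad([h,\mathsf R],\ \mathsf C^*\mathsf L).
$$
For the first two pairs, $\|\eta^{1/2}A\|_2\le C\varrho$ and $\|A'P_c\|\le CK$. For the third, $\|\eta^{1/2}A\|_2\le C\varrho^{1/2}$ and $\|A'P_c\|\le C\varrho K^{1/2}$. By (4.6), $\mathbb E|\partial_X\mathcal A|^2\le C\varepsilon^2\varrho^2$.

*The extra term.* Write $\mathsf q=\mathsf q^X+\mathsf q^\theta$ for the two parts of the direction. By (4.2),
$$
(\mathsf q,\mathcal L^{-1}\mathsf q)\le C\sum_i\mathsf q_i^2/\eta_i+CK|\mathsf q|_1^2 . \tag{4.12}
$$
We have $\frac12\partial_{h_i}\mathcal A=\eta_i(T^{\rm s}\chi-vh)_i$ and $(T\chi-vh)_i=\langle G(\chi-\eta h_i)G^*\rangle_i$. The $X$-derivative of the last expression is $-2\operatorname{Re}\operatorname{tr}(XQP_iG)$, where
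$$
Q=GfG^*+G\eta[h,G^*],\qquad\|\eta^{1/2}Q\eta^{1/2}\|_2=\|U'U'^*-\widehat G\mathsf C^*\|_2\le C\varrho^{1/2}.
$$
Up to its mirror image, $\mathsf q^X$ is thus a sum of independent centered vectors $\mathsf q^c$, one for each block of $X$. By (4.5),
$$
\mathbb E(\mathsf q_i^c)^2\le Cn^{-2}\mathsf t_c\eta_i^2\|Q_{ci}\|_2^2\min(K^2,nT_{ic}).
$$
The first option in the minimum gives $\sum_{i,c}\mathbb E(\mathsf q^c_i)^2/\eta_i\le C\varepsilon^2\varrho$. The second gives
$$
K\sum_c\mathbb E|\mathsf q^c|_1^2\le C\varepsilon\sum_c\mathsf t_c\Big(\sum_i\eta_i\|Q_{ci}\|_2^2\Big)\Big(\sum_i\eta_iT_{ic}\Big)\le C\varepsilon\varrho .
$$
Applying (4.12) to each $\mathsf q^c$ separately, we get $\mathbb E(\mathsf q^X,\mathcal L^{-1}\mathsf q^X)\le C\varepsilon\varrho$.

Finally, consider $\mathsf q^\vartheta$ with $|\vartheta|_\infty\le1$. The part coming from $\operatorname{tr}UhU^*$ satisfies $|\mathsf q_i|\le\|UP_i\|_2\|(\partial_\vartheta U)P_i\|_2$, where $\|UP_i\|_2^2\le C\varrho\eta_i$ and $\|U\|_2+\|\partial_\vartheta U\|_2\le C$. For this part, (4.12) is at most $CK$. By (4.1) and (4.9), the part coming from $\mathsf C$ satisfies $|(\mathsf q,h')|^2\le C\mathcal E(h)\mathcal E(h')$ for all $h'$. Hence $(\mathsf q,\mathcal L^{-1}\mathsf q)\le C\varrho$ for that part. Now (R2) gives $\mathbb E(\mathsf q^\theta,\mathcal L^{-1}\mathsf q^\theta)\le C\varepsilon^2K\le C\varepsilon\varrho$. ∎

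## 5. Step 3: Closing the bootstrap

Fix $E$, and let $\Omega'=\{T\le4R,\ |\gamma-m|_\infty\le c_0/2\}$. We have $\|G_s(m)\|\le CN^{10}$ for $s\le s_*$. A polynomially fine time grid and the modulus of continuity of Brownian motion therefore extend Proposition 3.1 as follows: w.h.p., for all $s\le s_*$, if $G_s(m)$ satisfies $\Omega'$, then it satisfies (a)–(e), with slightly larger constants.

Let $s_1\le s_*$ be the first time at which $G_s(m)$ violates $\Omega'$ or (a)–(e), with $s_1=s_*$ if there is none. The map $\omega\mapsto\gamma$ has Jacobian $\widetilde T\tau$. Before $s_1$, (c) and Lemma 2.6 show that it contracts $\ell^\infty$ distances by $1/2$ on a ball of constant radius about $m$. By (b), it has a unique fixed point there, and
$$
|\omega-m|_\infty\le C\sqrt{\log N}/\beta=o(1).
$$
The implicit function theorem makes $\omega$ smooth in $(s,H_s)$. By Lemma 2.6, $G_s(\omega)$ satisfies the first three hypotheses of Proposition 4.1, and also (d) and (e) in regime II. Define
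$$
\rho(s)=\max_{f\text{ probe}}(f,\Theta f).
$$

**Lemma 5.1 (Initial estimates).** *For large $C_1$, w.h.p. $G_0(m)$ satisfies $\Omega'$ strictly. Moreover, at $s=0$ we have $\Theta\le Cg^{-2}$ and $\rho(0)\le\rho_0$, where $\rho_0=Cg^{-2}$ in regime I and $\rho_0=CJ^{-1/3}$ in regime II. Here $C$ does not depend on $C_1$.*

*Proof.* At $s=0$ we have $\|G\|\le C$. Each $\gamma_a$ is a $C/n$-Lipschitz function of standard Gaussian variables, and $x=\mathbb E\gamma_a$ does not depend on $a$. Gaussian integration by parts gives
$$
1+(E+\sigma m+(1-\sigma)x)x=O(n^{-2}).
$$
The roots of the left side are $m$ and $\bar m/(1-\sigma)$, and $\operatorname{Im}x\ge0$. So $x=m+O(n^{-2})$, and Gaussian concentration proves the first claim.

W.h.p., $\|H_0\|\le C$ and $\|(H_0)_{ab}\|_2^2\ge cg^2$ for all $a\sim b$. By (4.1), $\mathcal E(h)\ge c\|[H_0,h]\|_2^2\ge cg^2|\nabla h|_2^2$. Let $\bar h$ be the mean of $h$, and $p=2d/(d-2)$. The Sobolev inequality on the discrete torus states that $|h-\bar h|_p\le C|\nabla h|_2$. Since $h=0$ on $O$, also $|\bar h|\le|O|^{-1/p}|h-\bar h|_p$. For $f\ge0$ with $|f|_1=2$, it follows that
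$$
|(vf,h)|^2\le Cg^{-2}(|f|_\infty+|O|^{-1})^{2/p}\,\mathcal E(h).
$$
The first identity in (4.2) now controls the part of $(f,\Theta f)$ indexed by $O^c\times O^c$. The second bounds the remainder by $C|f|_\infty$. Hence
$$
(f,\Theta f)\le Cg^{-2}(|f|_\infty+|O|^{-1})^{2/p}.
$$
Apply this to $\mathbf e_a+\mathbf e_b$ and to the probes. In regime II, use $2/p\ge1/3$ and the heat kernel bound
$$
(S^j)_{ab}\le C(1+j)^{-d/2},\qquad j\le2J\ll L. \tag{5.1}
$$
∎

**Lemma 5.2 (From averages to entries).** *Before $s_1$, and as long as $\Theta\le R$,*
$$
\Theta f\le C(\rho+\rho_0)\ \text{ for every probe }f,\qquad\Theta\le C(1+\rho+\rho_0).
$$
*Here $C$ does not depend on $C_1$.*

*Proof.* In regime I, $\Theta\le\rho$ by positivity of the entries. In regime II, (d) and $\Theta=T^{\rm s}(I+\mathsf t\Theta)$ give
$$
(I-S+\tau)\Theta=(I+\mathsf E)(I+\mathsf t\Theta).
$$
Since $\mathsf t\le\tau$, this implies $(I-S)\Theta\le I+o(1)$ entrywise. Iterating $J$ times,
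$$
\Theta\le\sum_{j<J}S^j+S^J\Theta+o(1). \tag{5.2}
$$
For a probe $f$ we have $S^J\Theta f\le\rho$, and $\sum_{j<J}S^jf\le CJ^{1-d/2}\le C\rho_0$ by (5.1). This proves the first bound. By symmetry of $\Theta$, that bound also gives $S^J\Theta\le C(\rho+\rho_0)$. Since $\sum_{j<J}S^j\le C$, (5.2) gives the second bound. ∎

*Proof of Theorem 2.5.* By Lemmas 5.1 and 5.2, we can fix $C_1$ so that $\Theta\le R/2$ at time zero, and so that the bound $\Theta\le R$ improves to $\Theta\le R/2$ whenever
$$
\rho\le2\rho_0\ \text{ (regime I)},\qquad\rho+\rho_0\le2\ \text{ (regime II)}. \tag{5.3}
$$
Let $s_2$ be the smaller of $s_1$ and the first time at which $\max\Theta=R$. Divide $[0,s_*]$ into $j_*=\lceil s_*/(\alpha\beta)\rceil$ intervals of length at most $\alpha\beta$, where $\alpha$ is a small constant chosen below. Since $\beta\ge\mathfrak d^3\log N$, the number $j_*$ is bounded. Once $\alpha$ is fixed, we choose $C_0$ so that $j_*=1$ in regime I, and $J$ so that $2^{j_*}\rho_0\le1$ in regime II.

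We claim that w.h.p. $\rho\le2^j\rho_0$ on the $j$-th interval, up to time $s_2$. Assume the claim for $j-1$, and stop the process when $\rho$ reaches $2^j\rho_0$. By Lemma 5.2, Proposition 4.1 applies to every probe with $\varrho=C2^j\rho_0$. Its last hypothesis follows from (e) in regime II, and from $\|\Phi\|_3^3\le\|\Phi\|\|\Phi\|_2^2\le CKR$ in regime I.

Since $\varepsilon\asymp1/\beta$, the drift of $(f,\Theta f)$ over the interval is at most $C\alpha\varrho$. Its quadratic variation is at most $C\alpha\varrho^2/\beta$. For small $\alpha$, the exponential martingale inequality shows that an increase by $2^{j-1}\rho_0$ has probability at most $e^{-c\beta/\alpha}$. We choose $\alpha$, independently of $C_0$ and $J$, so that this is as small a power of $N$ as needed. A union bound over the probes proves the claim.

Thus (5.3) holds up to $s_2$, and so does $\Theta\le R/2$. This gives $T\le R$ for $G_s(\omega)$. By Lemma 2.6 and (b), $G_s(m)$ satisfies $\Omega'$ strictly. Continuity forces $s_2=s_1=s_*$ w.h.p.

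At time $s_*$, (a) gives $\|G\|\le L^dK\le CN$. W.h.p. $\|H_\infty-H_{s_*}\|\le CN^{-5}$. The resolvent expansion therefore transfers (a)–(c) to $s=\infty$. It also extends them from an $N^{-5}$-net of energies to all $|E|\le2-\kappa$. ∎

## 6. Null vectors of a deformed GUE matrix

*Proof of Lemma 2.7(i).* Condition on $H_\infty$. The function $A(E)$ is defined outside a finite set. By spectral averaging, this set almost surely contains no eigenvalue $\lambda_k$ with $P_o\psi_k\ne0$.

Outside this set, $\mu$ is an eigenvalue of $A(E)+V$ exactly when $E$ is an eigenvalue of $H-\mu P_o$. If $\psi$ is the unit eigenvector of the latter, first-order perturbation theory gives $|\mathrm dE/\mathrm d\mu|=\|P_o\psi\|^2$. Change variables from $\mu$ to $E$ along each eigenvalue branch, and average over $V$. This proves the identity with $H_\infty-\mu P_o$ in place of $H_\infty$, for almost every $\mu$.

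These shifts preserve the null sets of the law of $H_\infty$, because $\sigma<S_{oo}$. So the identity holds for almost every $H_\infty$. ∎

*Proof of Lemma 2.7(ii).* Dividing $A,V,\zeta$ by $\sqrt\sigma$, we may take $\sigma=1$. Weyl's integration formula, applied to one eigenpair, gives
$$
\nu_A(\mathrm dw)\propto\exp\Big(-n\|Aw\|^2+\frac n2(w^*Aw)^2\Big)\,\mathbb E\big|w^*\operatorname{adj}(A+V)\,w\big|^2\,\mathrm dw .
$$
The exponential is the Gaussian weight of the constraint $Vw=-Aw$. The expression $w^*\operatorname{adj}(A+V)w$ is the determinant of $A+V$ compressed to $w^\perp$.

Put $y=\|(A-\zeta)w\|^2$ and $u=w^*Aw-2\operatorname{Re}\zeta$. The uniform probability measures are related by $\mathrm dw=|\det M|^2y^n\,\mathrm d\xi$. Completing the square, we find that $\nu_A$ is proportional to
$$
\mathcal W(\xi)\,\mathcal P(\xi)\,\mathrm d\xi,\qquad\mathcal W=y^2(ye^{1-y})^ne^{nu^2/2}.
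$$
Here $\mathcal P$ is an average of functions $|\xi^*B\xi|^2$ with $B$ Hermitian, normalized to have mean one. Since $\int|\xi^*B\xi|^2\mathrm d\xi\ge\|B\|^2/(n(n+1))$, we have $\mathcal P\le n(n+1)$.

*The total mass.* A direct computation gives $\xi^*M\xi=(u+\zeta)/y$. Its mean is $\operatorname{tr}M=\zeta$, and $\|M\|\le C$. By concentration on the sphere, $|u|+|y-1|\le C\sqrt{\log n/n}$ outside a set of probability $1/(2n(n+1))$. Where this bound holds, $\mathcal W\ge n^{-C}$. Hence
$$
\int\mathcal W\mathcal P\,\mathrm d\xi\ge n^{-C}. \tag{6.1}
$$

*Large values of $u$.* We use Biane's curve [4]. Let $F(z)=z^2+2\operatorname{tr}\log(A-z)$. For real $t$, let $\zeta_t$ be the lowest point of the closed upper half-plane with $\operatorname{Re}\zeta_t=\operatorname{Re}\zeta+t$ and $\operatorname{tr}|A-\zeta_t|^{-2}\le1$. Then $\zeta_0=\zeta$ and $\operatorname{Im}\zeta_t\le1$. The point $\zeta_t$ maximizes $\operatorname{Re}F$ on its vertical half-line, and $F'(\zeta_t)$ is real.

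Thus $\varphi(t)=\operatorname{Re}(F(\zeta_t)-F(\zeta))$ has derivative $F'(\zeta_t)$. Moreover,
$$
F'(\zeta_t)-F'(\zeta_{t'})=2(\zeta_t-\zeta_{t'})\big(1-\operatorname{tr}(A-\zeta_t)^{-1}(A-\zeta_{t'})^{-1}\big),
$$
and the trace has modulus at most one. Multiplying by $\overline{\zeta_t-\zeta_{t'}}$ and taking real parts shows that $\varphi$ is convex. We have $F'(\zeta)=0$ and $\operatorname{Re}F''(\zeta)\ge1$, so $\varphi(t)\ge\operatorname{Re}(F(\zeta+t)-F(\zeta))\ge t^2/4$ for $|t|\le c$. By convexity,
$$
\varphi(t)\ge c\min(t^2,|t|).
$$

Let $y_t=\|(A-\zeta_t)w\|^2$ and $b_t=\operatorname{Re}(\zeta_t^2-\zeta^2)$. Then
$$
y-y_t=2ut-2t^2+b_t,\qquad\int(y/y_t)^n\mathrm d\xi=\Big|\frac{\det(A-\zeta)}{\det(A-\zeta_t)}\Big|^2=e^{n(b_t-\varphi(t))}.
$$
Since $y\le2y_t+2t^2+2$, we have $y^2(y_te^{1-y_t})^n\le C(1+t^4)$. Combining these three facts,
$$
\int\mathcal W\,e^{-2n(t-u/2)^2}\mathrm d\xi\le C(1+t^4)e^{-n\varphi(t)}.
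$$
For $0\le u_0\le1$, integration over $|t|\ge u_0/2$ gives
$$
\int_{|u|\ge u_0}\mathcal W\,\mathrm d\xi\le Cn^{1/2}e^{-cnu_0^2}.
$$
On $\{|u|\le u_0\}$ we have $\mathcal W\le Ce^{nu_0^2/2}$. Therefore
$$
\int_{\mathcal X}\mathcal W\mathcal P\,\mathrm d\xi\le n^C\big(pe^{nu_0^2/2}+e^{-cnu_0^2}\big).
$$
Choose $nu_0^2=\min(n,\log(1/p))$, and divide by (6.1). ∎

## 7. Proof of the lower bounds

Fix an index $k$, a site $x$ and $\epsilon\in(0,1)$. Let $\mathsf D$ be the diagonal matrix with entry $\epsilon$ at $x$ and $1$ elsewhere. Define
$$
\mathcal T_x(H)=\lambda_k+\mathsf D(H-\lambda_k)\mathsf D .
$$
By Sylvester's law of inertia, $\lambda_k$ is also the $k$-th eigenvalue of $\mathcal T_x(H)$. Its eigenvector is proportional to $\mathsf D^{-1}\psi_k$. Thus $\mathcal T_x$ is a smooth bijection of the set of matrices with the given band pattern and simple $k$-th eigenvalue. Its inverse is obtained by replacing $\mathsf D$ with $\mathsf D^{-1}$.

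**Lemma 7.1.** *For every Borel set $\Xi\subset\{|\lambda_k|\le2\}$, we have $\mathbb P(\mathcal T_x\Xi)\ge\epsilon^{Cn}\,\mathbb P(\Xi)$.*

*Proof.* The differential of $\mathcal T_x$ is $\dot H\mapsto\mathsf D\dot H\mathsf D+(\psi_k^*\dot H\psi_k)(1-\mathsf D^2)$. This is a rank-one perturbation of a diagonal map. Its determinant is
$$
\epsilon^{2(2d+1)n}\|\mathsf D^{-1}\psi_k\|^2\ge\epsilon^{2(2d+1)n}.
$$
No off-diagonal entry increases in modulus. The entry $H_{xx}$ becomes $\epsilon^2H_{xx}+(1-\epsilon^2)\lambda_k$, whose square is at most $H_{xx}^2+4(1-\epsilon^2)$. So the Gaussian density is multiplied by at least $e^{-Cn(1-\epsilon^2)}\ge\epsilon^{2Cn}$. ∎

*Proof of Theorem 2.3.* Choose one site $x_a$ in each block. In both parts, let $\Xi$ be the event in the statement. We define subsets $\Xi_a\subset\Xi$ whose images $\mathcal T_{x_a}\Xi_a$ are disjoint. Lemma 7.1 then gives
$$
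\sum_a\mathbb P(\Xi_a)\le\epsilon^{-Cn}. \tag{7.1}
$$
Recall that, given $\lambda_k$ and $r_k$, the directions of the vectors $P_a\psi_k$ are independent and uniform.

(i) Let $M=nN^{c/n}$ and $\epsilon^2=n/(8M)$, and put
$$
\Xi_a=\Xi\cap\{N|\psi_k(x_a)|^2\ge n/4\}.
$$
On $\mathcal T_{x_a}\Xi_a$, the $k$-th eigenvector has its unique largest entry at $x_a$. So the images are disjoint.

On $\Xi$ we have $r_k\le M$, and $r_k$ has mean one. Hence at least $L^d/(2M)$ blocks satisfy $r_k(a)\ge1/2$. Fix such a block, and condition on $\lambda_k$, $r_k$ and $\Xi$. The numbers $N|\psi_k(x)|^2$ in this block are uniformly distributed on the convex set
$$
\mathcal K=\Big\{p\in[0,M]^n:\ \sum_xp_x=nr_k(a)\Big\}.
$$
This set contains a point $p^*$ whose $x_a$-coordinate is at least $n/2$. Its subset $\frac12(p^*+\mathcal K)$ has relative volume $2^{1-n}$, and the $x_a$-coordinate is at least $n/4$ there. Hence $\sum_a\mathbb P(\Xi_a)\ge2^{-n}L^dM^{-1}\mathbb P(\Xi)$. By (7.1),
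$$
\mathbb P(\Xi)\le2^n(8M/n)^{Cn}\,\frac{nM}N\le C^nn^2N^{Cc-1}.
$$
For $n\le c\log N$ and $c$ small, this is at most $N^{-1/2}$.

(ii) Let $\theta=2\sqrt c\,\min(1,n^{-1}\log N)$ and $\delta=\theta^2/4$, so that $r_k\le1+\delta$ on $\Xi$. Take $\epsilon^{-2}=1+\theta$ and
$$
\Xi_a=\Xi\cap\big\{r_k(a)\ge1-\delta,\ |\psi_k(x_a)|^2\ge\theta\|P_a\psi_k\|^2\big\}.
$$
We have $(1-\delta)(1+\theta^2)>1+\delta$. So on $\mathcal T_{x_a}\Xi_a$, block $a$ is the unique block of largest mass, and the images are disjoint.

On $\Xi$, at least half of the blocks satisfy $r_k(a)\ge1-\delta$. The last condition in $\Xi_a$ has conditional probability $(1-\theta)^{n-1}$. By (7.1) and $L^d\ge N^{3/4}$,
$$
\mathbb P(\Xi)\le2L^{-d}e^{Cn\theta}\le2N^{-3/4+C\sqrt c}\le N^{-1/2}
$$
for small $c$. ∎
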